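\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\ba}{\mathbf a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spreading breathers and the failure of soliton resolution for the cubic
Schr\"odinger equation on $\R^2\times\T$ and the cubic Klein--Gordon equation on $\R^2$}
\author{Claude}
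\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that soliton resolution fails for the cubic focusing nonlinear Schr\"odinger equation on $\R^2\times\T$ and for the real cubic focusing Klein--Gordon equation on $\R^2$. For each equation we construct Schwartz solutions which exist for all large times, stay bounded in the energy space, tend to zero uniformly, and emit no radiation. They are breathers of width $t^{1/3}$, and their profile is the ground state of the two dimensional $N$-coupled cubic Schr\"odinger system. On the cylinder we also find the mass threshold for this behavior. Bounded solutions which decay uniformly without scattering exist at every mass above $\frac12\|Q\|_{L^2}^2$, the scattering threshold of the infinite coupled system, and at no mass below it.

\bigskip
\noindent\textbf{Keywords}: soliton resolution, breather, resonant system, ground state, waveguide, Klein--Gordon equation.

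\bigskip
\noindent\textbf{Mathematics Subject Classification (2020)} Primary: 35Q55; Secondary: 35L71, 35B40.
\end{abstract}

\section{Introduction}

This article concerns the long time behavior of the focusing Schr\"odinger equation on the cylinder,
\begin{equation}\label{NLS}
i\partial_tu+\Delta_xu+\partial_y^2u=-|u|^2u,\qquad (x,y)\in\R^2\times\T,
\end{equation}
and of the focusing Klein--Gordon equation in the plane,
\begin{equation}\label{KG}
\partial_t^2u-\Delta u+u=u^3,\qquad x\in\R^2,\quad u(t,x)\in\R .
\end{equation}
The circle $\T=\R/2\pi\Z$ carries the normalized measure $dy/2\pi$. Equation \eqref{NLS} conserves the mass $\int|u|^2$ and the energy $\int\frac12|\nabla u|^2-\frac14|u|^4$. Equation \eqref{KG} conserves the energy $\int\frac12(u_t^2+|\nabla u|^2+u^2)-\frac14u^4$.

At large scales in $x$, both equations are modeled by the cubic Schr\"odinger system
\begin{equation}\label{RS}
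i\partial_tu_j+\Delta_xu_j=-\Big(2\sum_k|u_k|^2-|u_j|^2\Big)u_j,\qquad x\in\R^2 .
\end{equation}
For \eqref{NLS} the index runs over the Fourier modes in $y$ \cite{CGYZ}. For \eqref{KG} there are two components \cite{MN}, and they coincide because $u$ is real. Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1(\R^2)$. The ground state of \eqref{RS} with $N$ components is $u_j=e^{it}Q/\sqrt{2N-1}$, and its mass is $\frac N{2N-1}\|Q\|_2^2$.

The scattering theory of these equations is well developed. Following the approach of Z.~Hani and B.~Pausader \cite{HP}, the defocusing problem on the cylinder was solved in \cite{CGYZ,YZ}. In the focusing case, X.~Cheng, Z.~Guo, G.~Hwang and H.~Yoon \cite{CGHY}, and independently Y.~Luo \cite{L1}, proved that \eqref{RS} scatters below the mass $\frac12\|Q\|_2^2$. From this, \cite{CGHY} deduces scattering for \eqref{NLS} with data of sufficiently large scale. The system at its threshold mass is studied in \cite{CMZ}. Mass-energy thresholds and ground states for \eqref{NLS} are studied in \cite{L1,L2,L3}. For \eqref{KG}, R.~Killip, B.~Stovall and M.~Visan \cite{KSV} proved that every solution with energy below that of $Q$ either scatters or blows up.

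Beyond these thresholds, the expected description is the soliton resolution conjecture \cite{So,T}. It predicts that a global solution which is bounded in the energy space decouples into solitary waves and a free wave. This is known, for example, for the radial energy-critical wave equation in three dimensions \cite{DKM} and for radial damped Klein--Gordon equations \cite{BRS}. For \eqref{NLS} and \eqref{KG} the conjecture leaves no room for the multi-component solitons of \eqref{RS}, which in general are not limits of solitary waves of the original equation. We prove that these solitons do occur as final states. We state the results for the two equations in turn, writing $Q_\lambda(x)=\lambda^{-1}Q(x/\lambda)$ and $\cS$ for the Schwartz class.

\subsection{The Schr\"odinger equation on the cylinder}

\begin{theorem}[Spreading breathers on the cylinder]\label{thNLS}
Let $S\subset\Z$ be a finite set with $N\ge2$ elements, and let $\theta^\infty\in\R^S$. Let $u_+=u_+(x)$ satisfy $\widehat{u_+}\in C_c^\infty(\R^2\setminus\{0\})$, where $u_+=0$ is allowed. Define $\kappa>0$ by
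\[
\kappa^2=\frac{18\,\|Q\|_6^6}{N(2N-1)^2\|xQ\|_2^2}\sum_{j,k\in S,\ j\ne k}\frac1{(j-k)^2}.
\]
There are $T>0$, a real function $\gamma(t)=(3+o(1))\kappa^{-2/3}t^{1/3}$, and a solution $u\in C([T,\infty);\cS)$ of \eqref{NLS} such that, for every $r\ge0$,
\[
\Big\|u(t)-e^{it\Delta}u_+-\frac{e^{i\gamma(t)}}{\sqrt{2N-1}}\,Q_{(\kappa t)^{1/3}}(x)\sum_{k\in S}e^{i(\theta^\infty_k+ky-k^2t)}\Big\|_{H^r}\lesssim_r t^{-1/3}.
\]
\end{theorem}

These solutions satisfy $\|u(t)\|_\infty\lesssim t^{-1/3}$. Their radiation, that is, the weak limit of $e^{-it\Delta}u(t)$, is $u_+$. Their mass is $\|u_+\|_2^2+\frac N{2N-1}\|Q\|_2^2$, so they do not scatter. The next theorem shows that the constant of \cite{CGHY,L1} is the exact threshold for such behavior on the fixed cylinder.

\begin{theorem}[Mass threshold for decay without scattering]\label{thThr}
\leavevmode
\begin{enumerate}
\item[(i)] Let $M<\frac12\|Q\|_2^2$ and $E>0$. There is $\delta>0$ with the following property. If a solution of \eqref{NLS} on $[T,\infty)$ has mass at most $M$, $\sup_t\|u(t)\|_{H^1}\le E$, and $\limsup_{t\to\infty}\|u(t)\|_4<\delta$, then it scatters in $H^1$.
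\item[(ii)] For every $M>\frac12\|Q\|_2^2$ there is a Schwartz solution of mass $M$ on some interval $[T,\infty)$ which is bounded in $H^1$, tends to zero in $L^4\cap L^\infty$, and does not scatter.
\end{enumerate}
\end{theorem}

Soliton resolution fails even along a sequence of times, and even if the solitons are allowed to change with time. Call a nonzero global $H^1$ solution $w$ of \eqref{NLS} a \emph{solitary wave} if $|w(t,x,y)|=|w(0,g_tx,y+y_t)|$ for some Euclidean motions $g_t$ and some $y_t\in\T$. This includes all standing, traveling and rotating waves.

\begin{corollary}[Failure of soliton resolution]\label{cor}
Let $u$ be as in Theorem \ref{thNLS} with $N\ge3$. There are no times $t_n\to\infty$, integer $J\ge0$ and solitary waves $w_n^1,\dots,w_n^J$, bounded in $H^1$, such that
\[
\Big\|u(t_n)-e^{it_n\Delta}u_+-\sum_{j=1}^Jw_n^j(0)\Big\|_{H^1}+\sum_{j\ne l}\big\|w_n^j(0)\,w_n^l(0)\big\|_{L^1}\to0 .
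\]
\end{corollary}

\subsection{The Klein--Gordon equation in the plane}

The ground state of the two-component system gives a counterexample in Euclidean space.

\begin{theorem}[A spreading breather for the Klein--Gordon equation]\label{thKG}
The number $\big(18\|Q\|_2^2-\|Q\|_6^6\big)/\big(8\|xQ\|_2^2\big)$ is positive. Let $\kappa$ be its square root. There are $T>0$, a real function $\gamma(t)=(\frac32+o(1))\kappa^{-2/3}t^{1/3}$, and a real solution of \eqref{KG} with $(u,u_t)\in C([T,\infty);\cS\times\cS)$ such that, for every $r\ge0$,
\[
\Big\|(u,u_t)(t)-\frac2{\sqrt3}\,Q_{(\kappa t)^{1/3}}\big(\cos(t-\gamma(t)),-\sin(t-\gamma(t))\big)\Big\|_{H^r\times H^r}\lesssim_rt^{-1/3}.
\]
\end{theorem}

This solution has energy $\frac23\|Q\|_2^2$, which is $\frac43$ times the energy of $Q$. Its Fourier transform concentrates at the origin, so its radiation is zero. It contains no soliton either. Indeed $\|u(t)\|_\infty\to0$, whereas every nonzero static solution, and every Lorentz transform of one, has supremum norm larger than $1$. Thus soliton resolution fails for \eqref{KG}.

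\begin{remark}
The conjecture is sometimes stated for generic data only. Our results concern the version for all bounded solutions, and we make no claim of stability or genericity. The mechanism relies on the cubic power being mass-critical on $\R^2$.
\end{remark}

\begin{remark}
Small Klein--Gordon breathers can be written down as formal series \cite{FFHL}. Exponentially small radiation generally prevents these series from defining periodic solutions of finite energy; see \cite{SK,GGSZ} for the one dimensional case. Our solutions widen fast enough that errors beyond all orders do not accumulate. Solitons whose width tends to infinity are known for scale invariant equations \cite{DK,MP}, but there the profile is a soliton of the equation itself. The solutions above are weakly localized states of the kind that the general theory of \cite{LS} allows.
\end{remark}

We now describe the proof. Averaging the fast oscillations gives \eqref{RS}, whose ground state has zero energy at every scale $\lambda$. The next term of the averaged energy has size $\lambda^{-4}$, and we show that it is negative. On the cylinder this comes from the sextic normal form of the cubic equation on the circle, for which see \cite{BFG}; we include a short derivation. For \eqref{KG} it comes from the isoperimetric inequality. A solution with zero averaged energy must then satisfy $\dot\lambda^2\approx c\lambda^{-4}$, which gives $\lambda\sim t^{1/3}$.

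We turn this into an approximate solution with error $O(t^{-\infty})$, by a modulated expansion of the type used in \cite{RS,LMR}. We then correct it by integrating from infinity, as J.~Bourgain and W.~Wang did \cite{BW}. The main step is a polynomial bound for the linearized flow, where Gronwall's inequality gives only $\exp(Ct^{1/3})$. We use two facts. Local smoothing controls the resonance between the fast oscillations and high frequencies. The tangent space of our family of approximate solutions is isotropic, and the linearized energy is positive definite on the corresponding symplectic quotient.

Section \ref{s2} collects the properties of the ground state. Section \ref{s3} constructs the approximate solution, and Section \ref{s4} bounds the linearized flow. Theorems \ref{thNLS} and \ref{thKG} are proved in Section \ref{s5}. Theorem \ref{thThr} and Corollary \ref{cor} are proved in Section \ref{s6}.

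\subsection{Notation and preliminaries}

We write $A\lesssim B$ for $A\le CB$. The symbol $O(t^{-\infty})$ means $O(t^{-n})$ for every $n$, in every Schwartz seminorm where this applies. Put $\Lambda=1+z\cdot\nabla_z$. All inner products are real, $\la f,g\ra=\operatorname{Re}\int f\bar g$, and $\omega(f,g)=\la if,g\ra$ is the symplectic form.

We write both equations in the form
\begin{equation}\label{E}
i\partial_t\zeta=h\zeta-m\,\cN_t(m\zeta),\qquad \zeta(t,\cdot):\R^2\to\cH .
\end{equation}
For \eqref{NLS}, let $\cH=L^2(\T)$, $\epsilon=0$, and
\[
\zeta=e^{-it\partial_y^2}u,\qquad h=-\Delta_x,\qquad m=1,\qquad
\cN_t(a)=e^{-it\partial_y^2}\big(|e^{it\partial_y^2}a|^2e^{it\partial_y^2}a\big).
\]
For \eqref{KG}, let $\cH=\C$, $\epsilon=\frac12$, $h=2(\sqrt{1-\Delta}-1)$, $m=(1-\Delta)^{-1/4}$, and
\[
\zeta(t)=\tfrac12e^{2it}(m^{-1}u+imu_t)(2t),\qquad \cN_t(a)=e^{2it}(e^{-2it}a+e^{2it}\bar a)^3 .
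\]
In the second case $u(2t)=m(e^{-2it}\zeta+e^{2it}\bar\zeta)$, and $H^1_y$ will simply mean $\C$.

In both cases $\cN_t$ is $2\pi$-periodic in $t$ and is the gradient of a real quartic form. Its derivative $\cN_t'(a)$ is therefore a symmetric real-linear operator on $\cH$, and its norm is $\lesssim\|a\|_{H^1_y}^2$. Moreover,
\begin{gather}
\cN_t(e^{i\Gamma}a)=e^{i\Gamma}\cN_{t-\epsilon\Gamma}(a)\quad(\Gamma\in\R),\label{equiv}\\
m(\xi)^2|\xi|^2\le h(\xi)\le2m(\xi)^2|\xi|^2,\qquad
h=-\Delta-\tfrac\epsilon2\Delta^2+\cdots,\qquad m=1+\tfrac\epsilon2\Delta+\cdots.\label{symb}
\end{gather}
We expand $\cN_t=\sum_le^{ilt}\cN^l$. For \eqref{NLS}, $\cN^0(a)_k=(2\sum_j|a_j|^2-|a_k|^2)a_k$ in terms of Fourier coefficients. For \eqref{KG}, $\cN^0(a)=3|a|^2a$.

Let $L_c=-\Delta+1-cQ^2$. We use the following classical facts.

\begin{lemma}[\cite{W1,W2,Kw}]\label{lemQ}
$Q\in\cS$, $\|\nabla Q\|_2^2=\|Q\|_2^2=\frac12\|Q\|_4^4$, and $\|f\|_4^4\le2\|Q\|_2^{-2}\|f\|_2^2\|\nabla f\|_2^2$ on $H^1(\R^2)$. The operator $L_1$ is nonnegative, with kernel $\R Q$. The operator $L_3$ has exactly one negative eigenvalue, its kernel is spanned by $\partial_1Q,\partial_2Q$, it is nonnegative on $Q^\perp$, and $L_3\Lambda Q=-2Q$.
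\end{lemma}

\section{The ground state and the sextic correction}\label{s2}

For \eqref{NLS} and $\theta\in\R^S$, put $\ba_k=e^{i\theta_k+iky}/\sqrt{2N-1}$ and $\ba=\sum_{k\in S}\ba_k$. For \eqref{KG}, put $S=\{0\}$, $N=1$ and $\ba=\ba_0=1/\sqrt3$; the parameter $\theta$ is then absent. Since $\cN^0(\ba)=\ba$, the function $W_0=Q\ba$ solves $\Delta W_0-W_0+\cN^0(W_0)=0$. The linearized operator is
\[
\cL=-\Delta+1-Q^2B^0,\qquad B^0=(\cN^0)'(\ba).
\]
Let $P$ be the projection onto the Fourier modes outside $S$, with $P=0$ for \eqref{KG}. If $p_k,q_k$ are real, then
\[
B^0\sum_{k\in S}(p_k+iq_k)\ba_k=\sum_{k\in S}\Big(p_k+iq_k+\frac{4\sum_jp_j-2p_k}{2N-1}\Big)\ba_k,\qquad B^0P=\frac{2N}{2N-1}P .
\]
Hence $\cL$ is an orthogonal sum of operators $L_c$, with
\begin{equation}\label{split}
\begin{aligned}
&c=3\ \text{ on }\R\ba, &&c=\tfrac{2N-3}{2N-1}\ \text{ on }\{\textstyle\sum p_k\ba_k:\sum p_k=0\},\\
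&c=1\ \text{ on }\operatorname{span}_\R\{i\ba_k\},\qquad &&c=\tfrac{2N}{2N-1}\ \text{ on the range of }P .
\end{aligned}
\end{equation}
The two subspaces on the right are trivial for \eqref{KG}. Define
\[
\cZ=\operatorname{span}_\R\{iQ\ba_k\ (k\in S),\ \Lambda W_0,\ \partial_1W_0,\ \partial_2W_0\}.
\]
Since $Q$, $\Lambda Q$, $\partial_1Q$, $\partial_2Q$ are mutually orthogonal, Lemma \ref{lemQ} gives
\begin{equation}\label{Zprop}
\dim\cZ=N+3,\qquad \cL\cZ\subset\R W_0,\qquad W_0\perp\cZ,\qquad\omega=0\text{ on }\cZ\times\cZ .
\end{equation}

\begin{lemma}[Coercivity]\label{lemcoer}
Let $A_0=2\|Q\|_\infty^2$, and let $\pi_\cZ$ be the $L^2$ projection onto $\cZ$. There are $c,C>0$ such that, for all $f\in H^1(\R^2;\cH)$,
\[
\la(\cL+A_0P)f,f\ra\ge c\|f\|_{H^1(\R^2;\cH)}^2-C\la f,W_0\ra^2-C\|\pi_\cZ f\|_2^2 .
\]
\end{lemma}

\begin{proof}
We treat each summand in \eqref{split}. For $0<c<1$ we have $L_c\ge(1-c)(1-\Delta)$, because $L_1\ge0$. For $c\le2$ we have $L_c+A_0\ge1-\Delta$. The forms of $L_1$ and $L_3$ are compact perturbations of the squared $H^1$ norm, so they are coercive on any closed subspace on which they are strictly positive. For $L_1$ we take $Q^\perp$. For $L_3$, suppose $f\perp Q$ and $\la L_3f,f\ra=0$. Then $f$ minimizes the form on $Q^\perp$, so $L_3f\in\R Q$ and $f\in\operatorname{span}\{\Lambda Q,\partial_1Q,\partial_2Q\}$. Thus $L_3$ is strictly positive on $\{Q,\Lambda Q,\partial_1Q,\partial_2Q\}^\perp$.
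\end{proof}

\begin{lemma}[Solvability]\label{lemsolve}
Let $F$ be a radial Schwartz function with finitely many Fourier modes, and assume
\begin{equation}\label{solv}
\la F,iQ\ba_k\ra=0\qquad(k\in S).
\end{equation}
For each $\mu\in\R^S$ there are a unique function $w$ of the same kind, $\beta\in\R$, and $\nu\in\R^S$ with $\sum\nu_k=0$, such that
\[
\cL w=F+\tfrac\beta4|z|^2W_0-\sum_{k\in S}\nu_kQ\ba_k,\qquad\la w,Q\ba_k\ra=\mu_k,\qquad\la w,iQ\ba_k\ra=0 .
\]
The solution depends linearly and continuously on $(F,\mu)$, and smoothly on $\theta$.
\end{lemma}

\begin{proof}
On radial functions, $L_c$ is invertible for $0<c<1$ and for $c=3$. If $1<c<3$, it has a negative eigenvalue, since $\la L_cQ,Q\ra<0$. Its second radial min-max value is at least that of $L_3$, which is positive. So $L_c$ is invertible in this case too. The operator $L_1$ is invertible on $Q^\perp$. These inverses preserve $\cS$, as one sees by iterating $w=(1-\Delta)^{-1}(L_cw+cQ^2w)$.

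Thus, for any $(\beta,\nu)$, the equation and the last condition determine $w$. The contribution of $(\beta,\nu)$ to $\la w,Q\ba_k\ra$ is
\[
\|\ba_k\|_\cH^2\Big(\frac\beta8\|zQ\|_2^2-\nu_k\la L_c^{-1}Q,Q\ra\Big),\qquad c=\frac{2N-3}{2N-1}.
\]
Here we used $L_3^{-1}Q=-\frac12\Lambda Q$ and $\la\Lambda Q,|z|^2Q\ra=-\|zQ\|_2^2$. Since $\la L_c^{-1}Q,Q\ra>0$, this defines a bijection from the pairs $(\beta,\nu)$ onto $\R^S$. A change of $\theta$ only multiplies the Fourier modes by phases.
\end{proof}

The first correction to the averaged equation involves the sextic form
\[
G(a)=\sum_{l\ne0}\frac1l\,\|\cN^l(a)\|_\cH^2 .
\]

\begin{lemma}[The sextic form]\label{lemG}
For \eqref{KG}, $G(a)=\frac{17}8|a|^6$. For \eqref{NLS} and trigonometric polynomials $a$,
\[
G(a)=\frac12\sum_{j\ne k}\frac{|a_j|^4|a_k|^2}{(j-k)^2}.
\]
\end{lemma}

\begin{proof}
For \eqref{KG} we have $\cN_t(a)=e^{-4it}a^3+3|a|^2a+3e^{4it}|a|^2\bar a+e^{8it}\bar a^3$, and $-\frac14+\frac94+\frac18=\frac{17}8$.

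For \eqref{NLS}, the monomial $a_{k_1}a_{k_2}\bar a_{j_3}$ occurs in $\cN^l$ with $l=2(k_1-j_3)(k_2-j_3)$. Therefore
\[
G(a)=\sum\frac{a_{k_1}a_{k_2}a_{k_3}\bar a_{j_1}\bar a_{j_2}\bar a_{j_3}}{2(k_1-j_3)(k_2-j_3)},
\]
where the sum is over the indices with $\sum k_i=\sum j_i$, $\sum k_i^2=\sum j_i^2$ and nonzero denominator. For such indices the polynomial $\prod_i(k_i-X)-\prod_i(j_i-X)$ is a constant $d$.

If $d\ne0$, then $\prod_i(k_i-j_3)=d$, so the coefficient equals $(k_3-j_3)/2d$. It sums to zero over the permutations of the $k_i$ and of the $j_i$.

If $d=0$, the two triples agree up to order. Since $j_3\ne k_1,k_2$, we get $j_3=k_3$. These terms contribute
\[
\sum_{k_3}\ \sum_{k_1,k_2\ne k_3}\frac{(2-\delta_{k_1k_2})|a_{k_1}a_{k_2}a_{k_3}|^2}{2(k_1-k_3)(k_2-k_3)} .
\]
The terms with three distinct indices cancel, because the cyclic sum of $\frac1{(k_1-k_3)(k_2-k_3)}$ is zero. The terms with $k_1=k_2$ give the formula.
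\end{proof}

\section{Construction of the approximate solution}\label{s3}

We use the parameters $\sigma=1/\lambda$, $\theta$ and $\gamma$, and make the ansatz
\begin{equation}\label{ansatz}
U(t,x;\sigma,\theta,\gamma)=\sigma e^{i\Gamma}W(t-\epsilon\Gamma,z;\sigma,\theta),\qquad z=\sigma x,\quad\Gamma=\gamma+\tfrac b4|z|^2 .
\end{equation}
Here $W(\tau,z;\sigma,\theta)$ is $2\pi$-periodic in $\tau$. The parameters evolve by
\begin{equation}\label{ODE}
\dot\sigma=-b\sigma^3,\qquad\dot\theta=\sigma^2\nu,\qquad\dot\gamma=\sigma^2,
\end{equation}
where $b=b(\sigma,\theta)\in\R$, $\nu=\nu(\sigma,\theta)\in\R^S$ and $\sum\nu_k=0$. Put
\[
D=\nu\cdot\partial_\theta-b\sigma\partial_\sigma,\qquad\beta=b^2-Db,\qquad \mathsf J=i-\epsilon\partial_\tau,\qquad\Delta_b=\Delta+b\Lambda \mathsf J+\tfrac{b^2}4|z|^2\mathsf J^2 .
\]
By the chain rule and \eqref{equiv}, along \eqref{ODE} we have
\[
i\tfrac d{dt}U-hU+m\cN_t(mU)=\sigma^3e^{i\Gamma}\mathcal E(t-\epsilon\Gamma,z;\sigma,\theta),
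\]
where
\[
\mathcal E=i\sigma^{-2}\partial_\tau W+i\Big[D-b\Lambda+\Big(1+\frac{Db-2b^2}4|z|^2\Big)\mathsf J\Big]W+\Delta_bW+\cN_\tau(W)+\sigma^2\mathcal R .
\]
For \eqref{NLS}, $\mathcal R=0$. For \eqref{KG}, $h$ and $m$ act on $W$ as functions of $\sigma^2\Delta_b$. So $\mathcal R$ has an expansion in powers of $\sigma^2$, with coefficients built from $\Delta_b$ and $W$. By \eqref{symb} it begins with
\begin{equation}\label{R}
\mathcal R=\tfrac14\big[\Delta_b^2W+\Delta_b\cN_\tau(W)+\cN_\tau'(W)\Delta_bW\big]+O(\sigma^2).
\end{equation}
Let $\Pi$ denote the mean in $\tau$. Since $\Pi\mathsf J=i\Pi$,
\begin{equation}\label{mean}
\Pi\mathcal E=\big(iD+\Delta-1+\tfrac\beta4|z|^2\big)\Pi W+\Pi\cN_\tau(W)+\sigma^2\Pi\mathcal R .
\end{equation}

\begin{proposition}[Expansion to all orders]\label{propformal}
There are formal series
\[
W=W_0+\sum_{n\ge2}\sigma^nW_n,\qquad b=\sum_{n\ge1}\sigma^nb_n,\qquad\nu=\sum_{n\ge2}\sigma^n\nu_n
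\]
for which $\mathcal E=0$. The coefficients are smooth in $\theta$. Each $W_n$ is a trigonometric polynomial in $(\tau,y)$ with radial Schwartz coefficients. The coefficient $b_1$ is a positive constant, equal to $\kappa/3$ for \eqref{NLS} and to $2\kappa/3$ for \eqref{KG}.
\end{proposition}

\begin{proof}
Write $w_n=\Pi W_n$ and $\widetilde W_n=W_n-w_n$. If $b_1$ is constant, the coefficients of $\beta$ are $\beta_2=2b_1^2$ and
\begin{equation}\label{betan}
\beta_n=(n+2)b_1b_{n-1}+\text{terms determined by }b_j,\nu_j\text{ with }j\le n-2\qquad(n\ge3).
\end{equation}
At order $\sigma^n$, the equation $(1-\Pi)\mathcal E=0$ expresses $i\partial_\tau\widetilde W_{n+2}$ as a function of mean zero which depends only on $W_j$ for $j\le n$ and on $b_j,\nu_j$ for $j\le n-2$. This determines $\widetilde W_{n+2}$. In particular,
\[
\widetilde W_2=\sum_{l\ne0}l^{-1}e^{il\tau}\cN^l(W_0),\qquad\widetilde W_3=0 .
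\]
The equation $\Pi\mathcal E=0$ holds at orders $0$ and $1$. At order $n\ge2$ it reads
\begin{equation}\label{ordern}
\cL w_n=F_n+\tfrac{\beta_n}4|z|^2W_0-\sum_k\nu_{n,k}Q\ba_k .
\end{equation}
Here $F_n$ depends only on $\widetilde W_n$, on $W_j$ for $j<n$, and on $b_j,\nu_j$ for $j\le n-2$. At step $n$ we choose $(w_n,b_{n-1},\nu_n)$ so that \eqref{ordern} holds and $F_{n+1}$ satisfies \eqref{solv}.

\emph{Step $n=2$.} By the symmetry of $\cN_\tau'$, for every $c$ we have
\[
\la\Pi\cN_\tau'(W_0)\widetilde W_2,c\ra=\sum_{l\ne0}l^{-1}\la\cN^l(W_0),(\cN^l)'(W_0)c\ra=\tfrac12\la\nabla G(W_0),c\ra .
\]
For \eqref{NLS} this gives $F_2=\frac12\nabla G(W_0)$. By Lemma \ref{lemG}, $F_2$ is a real combination of the functions $Q^5\ba_k$, so it satisfies \eqref{solv}. Since $\la Q^5,\Lambda Q\ra=\frac23\|Q\|_6^6$,
\begin{equation}\label{sign1}
\la F_2,\Lambda W_0\ra=2G(\ba)\|Q\|_6^6=\frac{\|Q\|_6^6}{(2N-1)^3}\sum_{j,k\in S,\ j\ne k}\frac1{(j-k)^2}>0 .
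\end{equation}
For \eqref{KG}, Lemma \ref{lemG}, \eqref{R} and $\Delta Q=Q-Q^3$ give
\[
F_2=\ba\Big[\tfrac{17}{24}Q^5+\tfrac14\big(\Delta^2Q+\Delta Q^3+3Q^2\Delta Q\big)\Big]=\ba\Big[\tfrac14Q+\tfrac12Q^3-\tfrac1{24}Q^5\Big].
\]
Again \eqref{solv} holds, and
\begin{equation}\label{sign2}
\la F_2,\Lambda W_0\ra=\tfrac1{108}\big(18\|Q\|_2^2-\|Q\|_6^6\big).
\end{equation}
To see that this is positive, apply the isoperimetric inequality $4\pi\|f\|_2^2\le\|\nabla f\|_1^2$ to $f=Q^3$:
\[
\|Q\|_6^6\le\frac9{4\pi}\Big(\int Q^2|\nabla Q|\Big)^2<\frac9{4\pi}\|Q\|_4^4\|\nabla Q\|_2^2=\frac9{2\pi}\|Q\|_2^4 .
\]
The Cauchy--Schwarz step is strict because $\nabla Q(0)=0$. Inserting $e^{-|x|^2/2}$ in the Gagliardo--Nirenberg inequality of Lemma \ref{lemQ} gives $\|Q\|_2^2\le4\pi$. Hence $\|Q\|_6^6<18\|Q\|_2^2$.

Next, \eqref{mean} gives $F_3=b_1(\rho-2iw_2)$. Here $\rho=0$ for \eqref{NLS}, while for \eqref{KG} $\rho$ is the coefficient of $b$ in
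\[
\tfrac14\big[\Delta_b^2W_0+\Delta_b\cN^0(W_0)+(\cN^0)'(W_0)\Delta_bW_0\big].
\]
This expression is orthogonal to $iW_0$ for every $b$. Indeed, $\Delta_b$ is self-adjoint and $(\cN^0)'(W_0)(iW_0)=i\cN^0(W_0)$, so the first term contributes zero and the other two cancel. Hence $F_3$ satisfies \eqref{solv} provided $\la w_2,Q\ba_k\ra=0$ for all $k$.

We define $(w_2,\beta_2,\nu_2)$ by Lemma \ref{lemsolve} with $\mu=0$. Pairing \eqref{ordern} with $\Lambda W_0$ yields
\[
\beta_2=4\la F_2,\Lambda W_0\ra/\|zW_0\|_2^2 .
\]
By \eqref{sign1} and \eqref{sign2}, $\beta_2$ is a positive constant, and $b_1=\sqrt{\beta_2/2}$ has the stated value.

\emph{Step $n\ge3$.} The series for $W$ has no term of order one. So, by \eqref{mean},
\[
F_{n+1}=-inb_1w_n+b_{n-1}(\rho-2iw_2)+\text{terms fixed at earlier steps}.
\]
The middle term satisfies \eqref{solv} for any $b_{n-1}$. Thus \eqref{solv} for $F_{n+1}$ amounts to prescribing the numbers $\la w_n,Q\ba_k\ra$. Lemma \ref{lemsolve} provides $(w_n,\beta_n,\nu_n)$, and \eqref{betan} then determines $b_{n-1}$.
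\end{proof}

By Borel's lemma we can choose smooth functions $W,b,\nu$, defined for $0\le\sigma\le\sigma_0$ and $\theta$ near $\theta^\infty$, with these Taylor series and with $\sum\nu_k=0$. The function $W$ is Schwartz in $z$ and smooth in $(\tau,y)$. On the $\tau$-mode $l$, the operator $\Delta_b$ is the conjugate of $\Delta$ by $e^{i(1-\epsilon l)b|z|^2/4}$. It follows that $\sigma^2\mathcal E$ is a smooth function of $(\sigma,\theta)$ with values in the same class. Its Taylor series vanishes. Hence $\mathcal E$ and all its derivatives are $O(\sigma^\infty)$.

The equation $d\theta/d\sigma=-\nu/(b\sigma)$ is regular at $\sigma=0$, and we solve it with $\theta(0)=\theta^\infty$. Along this curve, $\frac d{dt}\lambda^3=3b_1+O(\lambda^{-1})$ and $d\lambda/d\gamma=b_1+O(\lambda^{-1})$. We obtain a solution of \eqref{ODE} for large $t$ with
\begin{equation}\label{param}
\lambda=(3b_1t)^{1/3}+O(1),\qquad\gamma/\lambda\to1/b_1,\qquad|b|+|\theta-\theta^\infty|\lesssim1/\lambda .
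\end{equation}
Let $\zeta_b(t)$ be the function \eqref{ansatz} along this solution. From now on $\ba$, $W_0$, $\cL$ and $\cZ$ are evaluated at $\theta^\infty$.

For \eqref{NLS} we add the radiation
\[
\zeta_r(t,x)=t^{-1}e^{i|x|^2/4t}\mathcal A(1/t,x/t),\qquad \mathcal A(0,\eta)=\frac1{4\pi i}\int e^{-ix\cdot\eta/2}u_+(x)\,dx .
\]
The equation $-i\partial_s\mathcal A+\Delta \mathcal A+|\mathcal A|^2\mathcal A=0$ determines a Taylor series at $s=0$ whose coefficients are supported in a fixed annulus. Let $\mathcal A(s,\eta)$ be a smooth function with this series, supported in that annulus. Then $\zeta_r$ solves \eqref{E} up to $O(t^{-\infty})$, and $\zeta_r-e^{it\Delta}u_+=O(1/t)$ in every $H^r$. Its spatial derivatives are $O(1/t)$ in $L^\infty$. It is supported in $|x|\sim t$, where $\zeta_b=O(t^{-\infty})$. For \eqref{KG} we put $\zeta_r=0$.

In both cases $\zeta_a=\zeta_b+\zeta_r$ satisfies
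\begin{equation}\label{approx}
e:=i\partial_t\zeta_a-h\zeta_a+m\cN_t(m\zeta_a)=O(t^{-\infty}).
\end{equation}

\section{Polynomial bound for the linearized flow}\label{s4}

Let $\mathcal U(t,t')$ be the propagator of
\begin{equation}\label{lin}
i\partial_tv=hv-m\,\cN_t'(m\zeta_a)\,mv
\end{equation}
on the space $X$ with norm $\|v\|_X^2=\la(1+h)v,v\ra$. It preserves $\omega$, because $\cN_t'$ is symmetric.

\begin{proposition}\label{proplin}
There are $T$ and $A$ such that $\|\mathcal U(t,t')\|_{X\to X}\lesssim(t')^A$ for $T\le t\le t'$.
\end{proposition}

We work in the moving frame $(\Xi_tv)(z)=\lambda(t)e^{-i\gamma(t)}v(\lambda(t)z)$. The map $\Xi_t$ also preserves $\omega$.

\subsection{The tangent solutions}

\begin{lemma}\label{lemY}
There are linear maps $Y(t):\R^{N+3}\to\cS$ with the following properties.
\begin{enumerate}
\item[(i)] For each $q$, the function $Y(t)q$ solves \eqref{lin} up to $O(t^{-\infty})|q|$.
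\item[(ii)] $\Xi_tY(t)=Z(t)\Phi(t)$, where $Z(t)=Z+O(1/\gamma)$ in $\cS$ and $Z$ is an isomorphism onto $\cZ$. The matrix $\Phi$ satisfies $\|\Phi\|\lesssim\log\gamma$ and $\|\Phi^{-1}\|\lesssim\gamma^6$.
\item[(iii)] $\omega(Y(t)q,Y(t)q')=O(t^{-\infty})|q||q'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=\log\lambda$, and let $(\delta\ell,\delta\theta,\delta\gamma)$ solve the linearization of \eqref{ODE}, with $\sum\delta\theta_k=0$. Differentiating the equation for $U$ in the parameters shows that
\[
(\delta\ell\,\partial_\ell+\delta\theta\cdot\partial_\theta+\delta\gamma\,\partial_\gamma)U
\]
solves \eqref{lin} up to $O(t^{-\infty})$. So do $\partial_{x_1}U$ and $\partial_{x_2}U$. The terms containing $\zeta_r$ are negligible because of its support. This gives $N+3$ independent solutions, and (i).

Let $Z(t)$ be the image under $\Xi_t$ of the differential of $U$ in $(\ell,\theta,\gamma)$, together with $\lambda\nabla_xU$. Up to $O(1/\gamma)$ its components are $-\Lambda W_0$, $\sum_ki\,\delta\theta_kQ\ba_k$, $iW_0$ and $\nabla W_0$. The matrix $\Phi$ is the direct sum of a fundamental matrix of the linearized system and $\lambda^{-1}I_2$. With $'=d/d\gamma$ along our orbit, that system is
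\[
\delta\ell'=-3b\,\delta\ell+O(\gamma^{-2})(|\delta\ell|+|\delta\theta|),\qquad
\delta\theta'=O(\gamma^{-2})(|\delta\ell|+|\delta\theta|),\qquad\delta\gamma'=-2\,\delta\ell .
\]
Here $b=\lambda'/\lambda>0$, so $\delta\ell$ and $\delta\theta$ are bounded. Then $(\lambda^3\delta\ell)'=O(\gamma)$, which gives $\delta\ell=O(1/\gamma)$ and $\delta\gamma=O(\log\gamma)$. By Liouville's formula $|\det\Phi|\sim\lambda^{-5}$, and Cramer's rule completes (ii).

By (ii) and \eqref{Zprop}, $\omega(Yq,Yq')=O(\gamma^{-1}\log^2\gamma)\to0$. By (i), its time derivative is $O(t^{-\infty})$. This proves (iii).
\end{proof}

\subsection{Almost conservation of the linearized energy}

For large integers $n$, define $t_n$ by $\gamma(t_n)=n$, and put $\lambda_n=\lambda(t_n)\sim n$. Let $h_n$ and $m_n$ have the symbols $\lambda_n^2h(\xi/\lambda_n)$ and $m(\xi/\lambda_n)$. Set
\[
\|\psi\|_n^2=\la(1+h_n)\psi,\psi\ra,\qquad\cL_n=h_n+1-m_nQ^2B^0m_n,\qquad H_n(\psi)=\la(\cL_n+A_0P)\psi,\psi\ra .
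\]
By \eqref{symb}, uniformly in $n$,
\begin{equation}\label{Hn}
\|\psi\|_n\sim\|m_n\psi\|_{H^1(\R^2;\cH)},\qquad H_n(\psi)\ge\la(\cL+A_0P)m_n\psi,m_n\psi\ra .
\end{equation}
Let $T_n=\Xi_{t_{n+1}}\mathcal U(t_{n+1},t_n)\Xi_{t_n}^{-1}$.

\begin{lemma}\label{lemstep}
$\|T_nf\|_{n+1}\sim\|f\|_n$ and $|H_{n+1}(T_nf)-H_n(f)|\lesssim n^{-1}\|f\|_n^2$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth, with $\|f\|_n=1$. Let $v$ solve \eqref{lin} with $\Xi_{t_n}v(t_n)=f$, and put
\[
\psi(s,z)=\lambda_ne^{-i(n+s)}v(t_n+\lambda_n^2s,\lambda_nz),\qquad0\le s\le s_n:=\frac{t_{n+1}-t_n}{\lambda_n^2}=1+O(1/n).
\]
On this interval $\lambda/\lambda_n=1+O(1/n)$ and $\gamma=n+s+O(1/n)$. By \eqref{param}, the same change of variables takes $m\zeta_a$ to $W_0+O(1/n)$ in $W^{1,\infty}_zH^1_y$; the radiation contributes $O(\lambda_n^2/t_n)=O(1/n)$. Using \eqref{equiv}, we obtain
\begin{equation}\label{psi}
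i\partial_s\psi=\cL_n\psi-m_n\big(Q^2\widetilde B(s)+R(s)\big)m_n\psi .
\end{equation}
Here $R$ has norm $O(1/n)$ on $H^1(\R^2;\cH)$, and $\widetilde B(s)=\cN'_\tau(\ba)-B^0$ with $\tau=t_n-\epsilon n+(\lambda_n^2-\epsilon)s$. Since $\widetilde B$ is periodic in $\tau$ with mean zero,
\begin{equation}\label{prim}
\widetilde B=\partial_sC,\qquad\|C(s)\|_{\cH\to\cH}\lesssim n^{-2}.
\end{equation}
The potential terms in \eqref{psi} are bounded for $\|\cdot\|_n$. So $\|\psi(s)\|_n\sim1$ by Gronwall's inequality.

The function $T_nf$ is obtained from $\psi(s_n)$ by a dilation with factor $1+O(1/n)$ and a phase $O(1/n)$. The dilation carries $m_n$ to $m_{n+1}$ and $\lambda_n^{-2}h_n$ to $\lambda_{n+1}^{-2}h_{n+1}$. Hence $\|T_nf\|_{n+1}\sim1$ and $H_{n+1}(T_nf)=H_n(\psi(s_n))+O(1/n)$.

The operator $\cL_n$ commutes with $P$ and is complex-linear on the range of $P$. So the flow $i\partial_s\psi=\cL_n\psi$ conserves $H_n$. Therefore, with $\phi=-i(\cL_n+A_0P)\psi$,
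\[
H_n(\psi(s_n))-H_n(f)=2\int_0^{s_n}\la m_n\phi,Q^2\widetilde Bm_n\psi\ra\,ds+O(1/n).
\]
By \eqref{psi}, $\psi$ and $(i\partial_s-h_n)\psi$ are bounded in the norm $\|\cdot\|_n$, while $\phi$ and $(i\partial_s-h_n)\phi$ are bounded in the dual norm.

Let $P_K$, $K=1,2,4,\dots$, be smooth radial Littlewood--Paley projections in $z$. They commute with $\widetilde B$ and $C$. Put $\psi_K=P_Km_n\psi$ and $\phi_L=P_Lm_n\phi$. Let
\[
\alpha_K=\|P_K\psi(0)\|_2+\|P_K(i\partial_s-h_n)\psi\|_{L^2_{s,z}},
\]
and define $\alpha_L'$ in the same way from $\phi$. Then
\begin{equation}\label{alpha}
\sum_K(1+h_n(K))\,\alpha_K^2+\sum_L(1+h_n(L))^{-1}\alpha_L'^{\,2}\lesssim1 .
\end{equation}
On the set $|\xi|\sim|\xi_1|\sim K$ we have $|\partial_1h_n|\gtrsim\min(K,n)$. If $\hat g$ is supported there, Plancherel's theorem in $(s,z_2)$ gives the local smoothing estimate
\[
\sup_{z_1}\|e^{-ish_n}g\|_{L^2_{s,z_2}}\lesssim\min(K,n)^{-1/2}\|g\|_2 .
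\]
The same holds with the coordinates exchanged. Duhamel's formula now yields
\[
\|Q\psi_K\|_{L^2_{s,z}}+K^{-2}\|Q\partial_s\psi_K\|_{L^2_{s,z}}\lesssim\min(K,n)^{-1/2}\alpha_K ,
\]
and likewise for $\phi_L$. For $K=1$ this is trivial.

We estimate $I_{KL}=\int_0^{s_n}\la\phi_L,Q^2\widetilde B\psi_K\ra\,ds$ in three cases.
\begin{itemize}
\item If $K\sim L$ and $K\ge n$, local smoothing gives $|I_{KL}|\lesssim n^{-1}\alpha_K\alpha_L'$.
\item If $K\sim L$ and $K<n$, we first integrate by parts using \eqref{prim}. Local smoothing then gives $|I_{KL}|\lesssim n^{-2}K\alpha_K\alpha_L'\le n^{-1}\alpha_K\alpha_L'$.
\item If $K\not\sim L$, then $\|P_LQ^2P_K\|_{L^2\to L^2}\lesssim\max(K,L)^{-10}$, also for slightly enlarged projections. Integrating by parts gives $|I_{KL}|\lesssim n^{-2}\max(K,L)^{-8}\alpha_K\alpha_L'$.
\end{itemize}
By \eqref{alpha}, $\sum_{K,L}|I_{KL}|\lesssim1/n$.
\end{proof}

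\subsection{Proof of Proposition \ref{proplin}}

Let $v$ solve \eqref{lin}. Put $\psi_n=\Xi_{t_n}v(t_n)$ and $Y_n=\Xi_{t_n}Y(t_n)=Z_n\Phi_n$. For large $n$ there is a unique decomposition
\[
\psi_n=r_n+Y_nq_n,\qquad r_n\perp\cZ,\quad q_n\in\R^{N+3}.
\]
Let $p_n$ be the linear form $\omega(r_n,Y_n\,\cdot\,)$, and define
\[
\cM_n^2=\|r_n\|_n^2+n^{14}|p_n|^2+n^{-14}|q_n|^2,\qquad
\mathcal F_n=H_n(r_n)+n^{14}|p_n|^2+n^{-14}|q_n|^2 .
\]
Since $iW_0\in\cZ$, Lemma \ref{lemY}(ii) gives
\begin{equation}\label{massdir}
|\la r_n,W_0\ra|=|\omega(r_n,iW_0)|\lesssim n^6|p_n|+n^{-1}\|r_n\|_n\lesssim\cM_n/n .
\end{equation}
Also $m_n-1=O(n^{-2})$ on $W_0$ and on $\cZ$. So \eqref{Hn}, \eqref{massdir} and Lemma \ref{lemcoer} show that $\mathcal F_n\sim\cM_n^2$ for large $n$.

By Lemma \ref{lemY}(i), $T_nY_n=Y_{n+1}+O(n^{-\infty})$. Hence
\begin{equation}\label{step}
T_nr_n=r_{n+1}+Z_{n+1}c_n+O(n^{-\infty}\cM_n),\qquad c_n=\Phi_{n+1}(q_{n+1}-q_n).
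\end{equation}
Applying $\pi_\cZ$ to \eqref{step} gives $|c_n|\lesssim\cM_n$. Thus
\[
\|r_{n+1}\|_{n+1}\lesssim\cM_n,\qquad n^{-7}|q_{n+1}-q_n|\lesssim\cM_n/n .
\]
Next take the symplectic product of \eqref{step} with $Y_{n+1}$. Since $T_n$ preserves $\omega$, Lemma \ref{lemY}(iii) gives $p_{n+1}=p_n+O(n^{-\infty}\cM_n)$. In particular $\cM_{n+1}\lesssim\cM_n$.

By Lemma \ref{lemstep} and \eqref{step},
\[
H_n(r_n)=H_{n+1}(r_{n+1}+Zc_n)+O(\cM_n^2/n).
\]
By \eqref{Zprop}, $(\cL_{n+1}+A_0P)Zc_n=\mu_nW_0+O(n^{-2}\cM_n)$ in $L^2$, where $|\mu_n|\lesssim\cM_n$. We have $\la W_0,Zc_n\ra=0$, and $|\la W_0,r_{n+1}\ra|\lesssim\cM_n/n$ by \eqref{massdir}. Therefore $H_n(r_n)=H_{n+1}(r_{n+1})+O(\cM_n^2/n)$.

Altogether,
\[
|\mathcal F_{n+1}-\mathcal F_n|\le\frac Cn\,\mathcal F_n .
\]
It follows that $\mathcal F_n\lesssim(n'/n)^{2C}\mathcal F_{n'}$ for large $n\le n'$. The ratio of $\cM_n$ and $\|v(t_n)\|_X$ is bounded above and below by fixed powers of $n\sim t_n^{1/3}$. Times between $t_n$ and $t_{n+1}$ are covered by the Gronwall bound in the proof of Lemma \ref{lemstep}. This proves the proposition. \qed

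\section{Proof of Theorems \ref{thNLS} and \ref{thKG}}\label{s5}

Let $\partial$ denote the derivatives in $x$ and $y$, and define
\[
\|v\|_{X^k}=\sum_{2|\alpha|+|\beta|\le k}\|x^\alpha\partial^\beta v\|_X .
\]
Suppose that $v$ solves \eqref{lin} and $2|\alpha|+|\beta|=k$. Then $x^\alpha\partial^\beta v$ solves \eqref{lin} with a source bounded in $X$ by $C\|v\|_{X^{k-1}}$. Indeed, the spatial derivatives of $m\zeta_a$ are bounded, and each commutator of $x^\alpha$ with $h$ or $m$ lowers $2|\alpha|+|\beta|$. Proposition \ref{proplin}, Duhamel's formula and induction on $k$ give
\[
\|\mathcal U(t,t')\|_{X^k\to X^k}\lesssim_k(t')^{A_k}\qquad(T\le t\le t'),
\]
where we may take $A_k$ increasing in $k$.

By \eqref{approx}, $\zeta=\zeta_a+v$ solves \eqref{E} if
\begin{equation}\label{fix}
v(t)=-\int_t^\infty\mathcal U(t,t')\big[i\,\mathcal Q(v)+i\,e\big](t')\,dt',
\end{equation}
where
\[
\mathcal Q(v)=m\big[\cN_t(m\zeta_a+mv)-\cN_t(m\zeta_a)-\cN_t'(m\zeta_a)mv\big].
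\]
Let $k\ge10$. For $v,v'$ in the unit ball of $X^k$, the Leibniz rule and Sobolev embedding give
\[
\|\mathcal Q(v)-\mathcal Q(v')\|_{X^k}\lesssim_k(\|v\|_{X^k}+\|v'\|_{X^k})\|v-v'\|_{X^k}.
\]
Since $e=O(t^{-\infty})$, the right side of \eqref{fix} is a contraction on the set
\[
\big\{v\in C([T_k,\infty);X^k):\ \|v(t)\|_{X^k}\le t^{-A_k-2}\big\}
\]
whenever $T_k$ is large enough. By uniqueness, the fixed points for different $k$ agree for large $t$. Persistence of regularity on the compact intervals $[T_{10},T_k]$ then gives $v\in C([T_{10},\infty);\cS)$, and $v=O(t^{-\infty})$.

By \eqref{ansatz} and \eqref{param}, in every $H^r$,
\[
\zeta(t)=e^{i\gamma(t)}Q_{(3b_1t)^{1/3}}\,\ba+\zeta_r(t)+O(t^{-1/3}).
\]
For \eqref{NLS} we have $u=e^{it\partial_y^2}\zeta$ and $3b_1=\kappa$. This is Theorem \ref{thNLS}. For \eqref{KG} we have $3b_1/2=\kappa$ and
\[
u(t)=2m\operatorname{Re}\big(e^{-it}\zeta(t/2)\big),\qquad u_t(t)=2m^{-1}\operatorname{Im}\big(e^{-it}\zeta(t/2)\big).
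\]
Since $(m^{\pm1}-1)Q_\lambda=O(\lambda^{-2})$ in $H^r$, Theorem \ref{thKG} follows with the phase $\gamma(t/2)$. \qed

\section{The mass threshold and the failure of resolution}\label{s6}

\subsection{Proof of Theorem \ref{thThr}}

For (ii), choose $N$ with $\frac N{2N-1}\|Q\|_2^2<M$, let $u_+$ carry the remaining mass, and apply Theorem \ref{thNLS}.

For (i) we use the scattering theorem for the system. We identify $\{v_j\}_{j\in\Z}$ with $v=\sum_jv_je^{ijy}$.

\begin{theorem}[{\cite[Theorem 1.1]{CGHY}; see also \cite{L1}}]\label{thCGHY}
Let $M<\frac12\|Q\|_2^2$ and $E>0$. If $\|v(0)\|_{L^2}^2\le M$ and $\|v(0)\|_{L^2_xH^1_y}\le E$, then the solution of \eqref{RS} is global and $\|v\|_{L^4_{t,x}H^1_y}\le C(M,E)$.
\end{theorem}

We count concentration events by means of weak limits of the nonlinear solution. B.~Kwak \cite{Kwak} uses weak limits in a related way. Below, $c$ and $C$ depend only on $M$ and $E$, and we pass to subsequences freely.

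Put $\|u\|_I=\|u\|_{L^4(I\times\R^2;L^2_y)}$ and $\|u\|_{1,I}=\|u\|_I+\|\nabla_{x,y}u\|_I$. The Strichartz estimates on $\R^2$ hold for functions with values in $L^2_y$, and $H^1$ solutions of \eqref{NLS} have finite norm $\|u\|_{1,I}$ on compact intervals \cite{CGYZ}. Since $\|f\|_{L^\infty_y}^2\lesssim\|f\|_{L^2_y}\|f\|_{H^1_y}$, we have
\[
\|u\|_{1,I}\lesssim E+\|u\|_I\|u\|_{1,I}^2 .
\]
By continuity there is $\eta=\eta(E)>0$ such that, if $\|u\|_I\le\eta$ and $a=\min I$, then
\begin{equation}\label{small}
\|u\|_{1,I}\le C,\qquad\|u-e^{i(t-a)\Delta}u(a)\|_I\lesssim\|u\|_I^2\|u\|_{1,I},
\end{equation}
and the last difference is at most $\eta/2$. In particular, $\|u\|_{[T,\infty)}<\infty$ implies scattering in $H^1$.

Suppose (i) fails. After time translations, we obtain solutions $u_n$ on $[0,\infty)$ which obey the mass and $H^1$ bounds and satisfy $\sup_t\|u_n(t)\|_4\to0$ and $\|u_n\|_{[0,\infty)}=\infty$. Fix an integer $J$. Choose consecutive intervals $I_n^j=[a_n^{j-1},a_n^j]$, $1\le j\le J$, with $a_n^0=0$ and $\|u_n\|_{I_n^j}=\eta$. Let $I_n$ be their union, and put $\zeta_n=e^{-it\partial_y^2}u_n$. We will show that $J\le C$, which is absurd.

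\emph{Frames.} Let $\mathcal G$ be the group of symmetries of $i\partial_t+\Delta_x$ generated by space-time translations, Galilean boosts, phase rotations and $L^2$-preserving dilations. It acts unitarily on free solutions.

By \eqref{small}, the free solution $f_n^j=e^{i(t-a_n^{j-1})\Delta_x}\zeta_n(a_n^{j-1})$ satisfies $\|f_n^j\|_{I_n^j}\ge\eta/2$. By the $H^1_y$ bound, one of its Fourier modes $|k|\le C$ has $L^4(I_n^j\times\R^2)$ norm at least $c$. We apply the profile decomposition of F.~Merle and L.~Vega \cite{MV} to this mode. It writes a bounded sequence of free $L^2$ solutions as a sum of fixed free solutions, moved by asymptotically orthogonal elements of $\mathcal G$, plus a remainder which is small in $L^4_{t,x}$. The masses of the profiles are summable, and the fourth powers of their $L^4$ norms decouple. So one profile has norm at least $c$ on $I_n^j$.

This gives $G_n^j\in\mathcal G$ with three properties. First, $G_n^jf_n^j\rightharpoonup e^{it\Delta}\phi^j$. Second, the images of $I_n^j\subset I_n$ converge to intervals $I^j\subset \widetilde I^j\subset[-\infty,\infty]$. Third,
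\begin{equation}\label{conc}
\|e^{it\Delta}\phi^j\|_{I^j}\ge c .
\end{equation}

\emph{Weak limits.} The function $v_n=G_n^j\zeta_n$ solves $i\partial_tv_n+\Delta_xv_n=-\cN_{\tau_n+\mu_n^2t}(v_n)$, where $\tau_n$ and $\mu_n$ are the time and the length scale of the frame. On the image of $I_n$, it is bounded in $L^\infty_tL^2_xH^1_y\cap L^4_{t,x}H^1_y$, and the right side is bounded in $L^{4/3}_{t,x}H^1_y$. These bounds may depend on $J$.

Local smoothing and the Christ--Kiselev lemma \cite{CK} bound $v_n$ locally in $L^2_tH^{1/2}_xL^2_y$. By the Aubin--Lions lemma, $v_n\to v^j$ in $L^2_{\rm loc}$. For every $g\in L^2$, Duhamel's formula gives
\[
|\la e^{-is\Delta}v_n(s)-e^{-is'\Delta}v_n(s'),g\ra|\lesssim_J\|e^{it\Delta}g\|_{[s,s']} .
\]
So $e^{-it\Delta}v_n(t)$ is weakly equicontinuous up to the endpoints, finite or infinite. It follows that $e^{-it\Delta}v^j(t)$ tends weakly to $\phi^j$ as $t\downarrow\inf I^j$. Likewise, as $t\downarrow\inf\widetilde I^j$, it tends weakly to a function $\chi^j$ such that
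\begin{equation}\label{initial}
G_n^j\big(e^{it\Delta_x}u_n(0)\big)\rightharpoonup e^{it\Delta}\chi^j .
\end{equation}

In particular $v^j\ne0$. Since $\|v_n(t)\|_{L^4_xL^2_y}\le\mu_n^{1/2}\sup_t\|u_n(t)\|_4$, we must have $\mu_n\to\infty$. The bound on $\cN_t'$ shows that $\cN_{\tau_n+\mu_n^2t}(v_n)-\cN_{\tau_n+\mu_n^2t}(v^j)\to0$ in $L^1_{\rm loc}$. By the Riemann--Lebesgue lemma, $\cN_{\tau_n+\mu_n^2t}(v^j)\rightharpoonup\cN^0(v^j)$. Thus $v^j$ solves \eqref{RS}, and Theorem \ref{thCGHY} gives $\|v^j\|_{\widetilde I^j}\le C$.

By the Strichartz estimates, the two endpoint limits above are strong. Conservation of mass and \eqref{conc} give $\|\chi^j\|_2=\|\phi^j\|_2\ge c$. Also $\|\cN^0(a)\|_{L^2_y}\le2\|a\|_{L^2_y}^3$. So \eqref{conc} and Duhamel's formula give $\|v^j\|_{I^j}+\|v^j\|_{I^j}^3\ge c$.

\emph{Counting.} For each pair $j,l$, the sequence $G_n^j(G_n^l)^{-1}$ either converges in $\mathcal G$ or leaves every compact set. In the first case we call $j$ and $l$ equivalent. Equivalent indices give the same limit solution up to a symmetry, and their intervals have disjoint interiors. Hence each class has at most $C$ elements. In the second case $G_n^j(G_n^l)^{-1}$ tends weakly to zero on free solutions. So \eqref{initial} and Bessel's inequality give $\sum\|\chi^j\|_2^2\le M$, where we take one index from each class. Hence there are at most $C$ classes, and $J\le C$. \qed

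\subsection{Proof of Corollary \ref{cor}}

Suppose that such a decomposition exists. By Theorem \ref{thNLS}, the sum $\sum_jw_n^j(0)$ tends to zero in $L^4$. For $j\ne l$, the products $w_n^j(0)w_n^l(0)$ are bounded in $L^3$ and tend to zero in $L^1$, hence in $L^2$. Therefore
\[
\|w_n^j(0)\|_4\to0\ \text{ for each }j,\qquad\sum_j\|w_n^j(0)\|_2^2\to\frac N{2N-1}\|Q\|_2^2<\|Q\|_2^2 .
\]
The $L^4$ norm of a solitary wave is a nonzero constant. So a solitary wave does not scatter, and its $H^1$ norm is constant by the conservation laws. Theorem \ref{thThr}(i) gives $\liminf_n\|w_n^j(0)\|_2^2\ge\frac12\|Q\|_2^2$ for each $j$. It follows that $J=1$, and we write $w_n=w_n^1$.

The nonlinearity $|w_n|^2w_n$ tends to zero in $L^\infty_tH^{-1}$. So, for fixed $t$, $w_n(t)-e^{it\Delta}w_n(0)\to0$ in $H^{-1}$, and by interpolation in $L^2$. We may assume that $t_n\to t_*$ modulo $2\pi$. Put $g(t,y)=\sum_{k\in S}e^{i(\theta^\infty_k+ky-k^2t)}$. By Theorem \ref{thNLS}, for each fixed $t$,
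\[
\int_{\R^2}|w_n(t,x,y)|^2\,dx\to\frac{\|Q\|_2^2}{2N-1}\,|g(t_*+t,y)|^2\qquad\text{in }L^1(\T).
\]
As $t$ varies, the left side is only translated in $y$. Hence every $|g(t,\cdot)|^2$ is a translate of $|g(0,\cdot)|^2$.

Write $S=\{k_1<\dots<k_N\}$ and $\varrho(t,y)=|g(t,y+(k_1+k_N)t)|^2$. The Fourier coefficient of $\varrho(t,\cdot)$ at frequency $d$ is
\[
\sum_{k,k'\in S,\ k-k'=d}e^{i(\theta_k^\infty-\theta_{k'}^\infty)}\,e^{-id(k+k'-k_1-k_N)t}.
\]
For $d=k_N-k_1$ this is a nonzero constant. So $\varrho(t,\cdot)$ ranges over finitely many translates of $\varrho(0,\cdot)$, and by continuity it does not depend on $t$. Now take $d=k_N-k_2$, which is positive because $N\ge3$. The time frequencies in the sum are distinct, and the pair $(k_N,k_2)$ contributes the nonzero frequency $d(k_2-k_1)$. So this coefficient depends on $t$, which is a contradiction. \qed

\begin{thebibliography}{99}

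\bibitem{BFG} J. Bernier, E. Faou, and B. Gr\'ebert, Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations, Ann. PDE 6 (2020).

\bibitem{BW} J. Bourgain and W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997).

\bibitem{BRS} N. Burq, G. Raugel, and W. Schlag, Long time dynamics for damped Klein--Gordon equations, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{CGHY} X. Cheng, Z. Guo, G. Hwang, and H. Yoon, Global well-posedness and scattering of the two dimensional cubic focusing nonlinear Schr\"odinger system, arXiv:2202.10757.

\bibitem{CGYZ} X. Cheng, Z. Guo, K. Yang, and L. Zhao, On scattering for the cubic defocusing nonlinear Schr\"odinger equation on waveguide $\R^2\times\T$, arXiv:1705.00954.

\bibitem{CMZ} X. Cheng, Z. Ma, and J. Zheng, Classification of the minimal-mass blowup solutions to the two dimensional focusing cubic nonlinear Schr\"odinger system, arXiv:2504.01674.

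\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).

\bibitem{DK} R. Donninger and J. Krieger, Nonscattering solutions and blowup at infinity for the critical wave equation, Math. Ann. 357 (2013).

\bibitem{DKM} T. Duyckaerts, C. Kenig, and F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).

\bibitem{FFHL} G. Fodor, P. Forg\'acs, Z. Horv\'ath, and \'A. Luk\'acs, Small amplitude quasibreathers and oscillons, Phys. Rev. D 78 (2008).

\bibitem{GGSZ} O. Gomide, M. Guardia, T. Seara, and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, Invent. Math. (2025).

\bibitem{HP} Z. Hani and B. Pausader, On scattering for the quintic defocusing nonlinear Schr\"odinger equation on $\R\times\T^2$, Comm. Pure Appl. Math. 67 (2014).

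\bibitem{KSV} R. Killip, B. Stovall, and M. Visan, Scattering for the cubic Klein--Gordon equation in two space dimensions, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{Kwak} B. Kwak, Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$, arXiv:2411.18163.

\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{LMR} S. Le Coz, Y. Martel, and P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016).

\bibitem{LS} B. Liu and A. Soffer, The large time asymptotic solutions of nonlinear Schr\"odinger type equations, Appl. Numer. Math. 199 (2024).

\bibitem{L1} Y. Luo, Large data global well-posedness and scattering for the focusing cubic nonlinear Schr\"odinger equation on $\R^2\times\T$, arXiv:2202.10219.

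\bibitem{L2} Y. Luo, A Legendre--Fenchel identity for the nonlinear Schr\"odinger equations on $\R^d\times\T^m$: theory and applications, arXiv:2307.16153.

\bibitem{L3} Y. Luo, Sharp mass-threshold for Dancer-type solutions of the focusing mass-critical NLS on $\R^d\times\T$, arXiv:2606.05707.

\bibitem{MP} Y. Martel and D. Pilod, Full family of flattening solitary waves for the critical generalized KdV equation, Comm. Math. Phys. 378 (2020).

\bibitem{MN} N. Masmoudi and K. Nakanishi, From nonlinear Klein--Gordon equation to a system of coupled nonlinear Schr\"odinger equations, Math. Ann. 324 (2002).

\bibitem{MV} F. Merle and L. Vega, Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D, Internat. Math. Res. Notices (1998).

\bibitem{RS} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011).

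\bibitem{SK} H. Segur and M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, Phys. Rev. Lett. 58 (1987).

\bibitem{So} A. Soffer, Soliton dynamics and scattering, Proceedings of the International Congress of Mathematicians, Vol. III, Madrid, 2006.

\bibitem{T} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{W1} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983).

\bibitem{W2} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).

\bibitem{YZ} K. Yang and L. Zhao, Global well-posedness and scattering for mass-critical, defocusing, infinite dimensional vector-valued resonant nonlinear Schr\"odinger system, SIAM J. Math. Anal. 50 (2018).

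\end{thebibliography}

\end{document}
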